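\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[linesnumbered,ruled,vlined]{algorithm2e}
\usepackage{amsmath,amssymb,amsthm,booktabs,fullpage}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\cQ}{\mathcal{Q}}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}{Claim}[section]
\newtheorem{observation}{Observation}[section]

\title{Online Scheduling with Bounded Migration\\ and a Buffer of Empty Slots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how much migration is needed to keep an online schedule on identical machines within a factor $1+\epsilon$ of the optimal makespan.
An algorithm has migration factor $\beta$ if, whenever a job of size $p$ arrives, it moves earlier jobs of total size at most $\beta p$.
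Sanders, Sivadasan, and Skutella showed that $\beta=2^{\tilde O(1/\epsilon)}$ is enough.
We decide whether a polynomial in $1/\epsilon$ is enough in three variants, which differ in whether migration is bounded per step or amortized, and whether jobs may depart.
For the original worst-case\&arrival-only case, we prove a lower bound of $2^{\Omega(1/\epsilon)}$, even for randomized algorithms.
For the amortized\&dynamic case, we prove the same lower bound.
Both bounds are optimal up to a polylogarithmic factor in the exponent.
For the amortized\&arrival-only case, we give a deterministic algorithm with factor $\tilde O(1/\epsilon^5)$ and a lower bound of $\Omega(1/\epsilon)$.
\end{abstract}

\section{Introduction}
Makespan minimization on identical machines is among the oldest problems in online computation~\cite{Graham}.
Jobs arrive one at a time, each must be assigned to one of $m$ machines, and the largest machine load should be small.
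If assignments are final, no online algorithm comes close to the optimum.

In this paper, we consider the \emph{bounded migration} model of Sanders, Sivadasan, and Skutella~\cite{SSS}, in which earlier jobs may be moved.
The total size moved in a step is limited to $\beta$ times the size of the job that triggers the step.
We call this the \emph{worst-case} setting.
In the \emph{amortized} setting, unused allowance can be saved for later steps.
We also distinguish \emph{arrival-only} inputs from \emph{dynamic} inputs, where jobs may depart.
Our question is how $\beta$ must grow if the makespan is to stay within a factor $1+\epsilon$ of the optimum.

A small example shows the difference between the two budgets.
Let $m=2$, and let jobs of sizes $3,3,2,2$ be scheduled optimally as $\{3,2\},\{3,2\}$.
If another job of size $2$ arrives, the only optimal schedule is $\{3,3\},\{2,2,2\}$.
Reaching it moves jobs of total size $5$.
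This step needs $\beta\ge 5/2$ in the worst-case setting, but only $\beta\ge 5/12$ in the amortized setting.

\subsection*{Related work}
Without migration, the best deterministic competitive ratio for large $m$ lies between $1.88$ and $1.9201$~\cite{Rudin,FW}.
A reordering buffer whose size depends only on $m$ lowers it to about $1.466$, but no further~\cite{EOW}.

Sanders et al.~\cite{SSS} gave a $(1+\epsilon)$-competitive algorithm with worst-case migration factor $2^{\tilde O(1/\epsilon)}$, where $\tilde O$ hides factors polylogarithmic in $1/\epsilon$.
Skutella and Verschae~\cite{SV} obtained an amortized factor $2^{\tilde O(1/\epsilon)}$ for dynamic inputs.
Their result also covers \emph{machine covering}, where the smallest load is maximized.

For bin packing with asymptotic ratio $1+\epsilon$, the exponential factor of Epstein and Levin~\cite{EL} was reduced to a polynomial by Jansen and Klein~\cite{JK}, and this was extended to dynamic inputs by Berndt, Jansen, and Klein~\cite{BJK}.
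These algorithms may open extra bins, which has no counterpart in scheduling.
For scheduling, G\'alvez, Soto, and Verschae~\cite{GSV} achieved polynomial migration with ratio $4/3+\epsilon$.
To our knowledge, for ratio $1+\epsilon$, neither a polynomial upper bound nor a superpolynomial lower bound was known in any of the settings above.

The closest negative result is due to Berndt, Jansen, and Lassota~\cite{BJL}.
They constructed integer programs with exponential sensitivity whose columns form a subset of the bin packing configurations.
A scheduling algorithm may use all configurations and may exceed the optimum by a factor $1+\epsilon$, so their result does not bound migration.
Chen, Jansen, and Zhang~\cite{CJZ} encoded combinatorial structure in small integer job sizes to bound the running time of offline approximation schemes.

\subsection*{Our results}
Table~\ref{table:summary} lists our results.
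Polynomial migration is impossible in the worst-case\&arrival-only case and in the amortized\&dynamic case, and it is possible in the amortized\&arrival-only case.
We do not determine the polylogarithmic factors in the exponents of the first two rows, or the degree of the polynomial in the third.

\begin{table}[ht]
\centering
\caption{Migration factors of $(1+\epsilon)$-competitive algorithms. The lower bounds also hold for randomized algorithms.}
\label{table:summary}
\small
\begin{tabular}{l|c|cc}\toprule
variant & lower bound & previous upper bound & new upper bound\\\midrule
worst-case\&arrival-only & $2^{\Omega(1/\epsilon)}$ (Thm.~\ref{thm:worst}) & $2^{\tilde O(1/\epsilon)}$~\cite{SSS} & ---\\
amortized\&dynamic & $2^{\Omega(1/\epsilon)}$ (Thm.~\ref{thm:dynamic}) & $2^{\tilde O(1/\epsilon)}$~\cite{SV} & ---\\
amortized\&arrival-only & $\Omega(1/\epsilon)$ (Thm.~\ref{thm:amlower}) & $2^{\tilde O(1/\epsilon)}$~\cite{SSS} & $\tilde O(1/\epsilon^5)$ (Thm.~\ref{thm:upper})\\\bottomrule
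\end{tabular}
\end{table}

Our algorithm takes the idea of a buffer from the work of Han, Kawase, Makino, and Yokomaku~\cite{HKMY} on online knapsack with a resource buffer.
Their algorithm divides items into geometric classes relative to a moving threshold.
It stocks a buffer for each class, so that whatever the future requires can be supplied from within the class.
We use this idea with space in place of items: each size class gets a buffer of \emph{empty slots}.
In our problem the classes compete for the same machines, and the main task is to size their buffers so that they rarely have to be rebuilt.

Han et al.\ also prove a lower bound by placing sizes close to a coarse grid and ending the input with the complement of an item that the algorithm has given up.
Our lower bounds are similar in outline.
Our main ingredient is an instance on a grid of only $O(1/\epsilon)$ points with two possible completions, whose optimal schedules disagree on every one of $2^{\Omega(1/\epsilon)}$ machines.

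Several other ingredients are borrowed.
The rounding, the treatment of small jobs, and the local repair in Lemma~\ref{lem:repair} follow Sanders et al.~\cite{SSS}.
We prove that lemma by the Steinitz argument of Eisenbrand and Weismantel~\cite{EW}.
Placeholders for future items are common in bin packing (see, e.g.,~\cite{AKS}).
Algorithm~\ref{alg:few} adapts the halving method of online learning~\cite{Littlestone}, and the use of a sum of squares to exclude unwanted triples goes back to Behrend~\cite{Behrend}.

\section{Preliminaries}
A \emph{schedule} assigns each job to one of $m$ machines.
The \emph{load} of a machine is the total size of its jobs, and the \emph{makespan} is the largest load.
In step $t$, a job of size $p_t>0$ arrives or, for dynamic inputs, departs.
The algorithm then outputs a schedule of the jobs that are present.
It is \emph{$(1+\epsilon)$-competitive} if, after every step, its makespan is at most $(1+\epsilon)\OPT$, where $\OPT$ is the optimal makespan of these jobs.

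The \emph{migration} $M_t$ is the total size of the jobs that are present before and after step $t$ and change machine in that step.
The algorithm has \emph{worst-case migration factor} $\beta$ if $M_t\le\beta p_t$ for all $t$.
It has \emph{amortized migration factor} $\beta$ if $\sum_{s\le t}M_s\le\beta\sum_{s\le t}p_s$ for all $t$.
The factor must hold for every $m$ and every input.
For a randomized algorithm, the makespan and $M_t$ are replaced by their expectations, and the input is fixed in advance.

For a set $I$ of jobs and two schedules $A,A'$, let $\dist_I(A,A')$ be the total size of the jobs of $I$ that are on different machines in $A$ and $A'$.
This distance satisfies the triangle inequality.
Thus, passing from $A$ to $A'$ while $I$ is present takes migration at least $\dist_I(A,A')$.

\begin{observation}\label{obs:exact}
If all sizes are integers and $\OPT\le 1/(4\epsilon)$, then the schedule of a $(1+\epsilon)$-competitive algorithm is optimal with probability at least $3/4$.
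\end{observation}
\begin{proof}
The makespan minus $\OPT$ is a nonnegative integer with expectation at most $1/4$.
\end{proof}

The only external result used in our proofs is the following form of the Steinitz lemma.
\begin{lemma}[Grinberg and Sevast'yanov~\cite{GS}]\label{lem:steinitz}
If finitely many vectors in $\mathbb R^d$ have $\ell_\infty$-norm at most $\kappa$ and sum to zero, then they can be ordered so that every partial sum has $\ell_\infty$-norm at most $d\kappa$.
\end{lemma}

\section{Worst-case\&Arrival-only Case}\label{sec:worst}
In this section, we show that the worst-case migration factor must be exponential in $1/\epsilon$.

\begin{theorem}\label{thm:worst}
Let $0<\epsilon\le 1/4800$, $L\coloneq\lfloor 1/(1600\epsilon)\rfloor$, and $m\coloneq 2^{L+1}-3$.
On $m$ machines, every $(1+\epsilon)$-competitive algorithm, deterministic or randomized, has worst-case migration factor at least $m/36=2^{\Omega(1/\epsilon)}$.
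\end{theorem}

Let $U:=21L$ and $C:=19U+3$.
Since $L\ge3$, we have $C\le 400L\le 1/(4\epsilon)$.
For $i=1,\dots,L$, define a triple $P_i$ and a number $n_i$ by
\[
P_i:=(i,\,i+1,\,i+1),\quad n_i:=3\cdot2^{i-1}\quad(i<L),
\qquad
P_L:=(L,L,L),\quad n_L:=2^{L-1}.
\]
Note that $\sum_i n_i=m$.
Let $s_i$ be the sum of the entries of $P_i$, so that $7s_i\le U$.
We use three kinds of jobs:
\begin{itemize}
\item an \emph{anchor} of type $i\in\{1,\dots,L\}$ has size $11U-7s_i$, which is at least $10U$;
\item a \emph{balance job} with bit $c\in\{0,1\}$ has size $5U+3c$;
\item a \emph{level job} of level $i\in\{1,\dots,L\}$ with bit $a\in\{0,1\}$ has size $U+7i+a$.
\end{itemize}
The set $I$ consists of
\begin{itemize}
\item $n_i$ anchors of type $i$, for $i=1,\dots,L$;
\item $(m-1)/2$ balance jobs with each of the two bits;
\item $3\cdot2^{i-1}$ jobs of level $i$ with each of the two bits, for $i=2,\dots,L$.
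\end{itemize}
For $\sigma\in\{0,1\}$, the \emph{completion} $J_\sigma$ consists of three jobs of level $1$ with bit $\sigma$ and one balance job with bit $1-\sigma$.
Its total size is $8U+24\le 9U$.
Let $a_i^\sigma:=(\sigma+i-1)\bmod 2$.

The theorem rests on three claims.
\begin{claim}\label{claim:exist}
The jobs of $I\cup J_\sigma$ have a schedule in which every load is $C$. In particular, their optimal makespan is $C$.
\end{claim}
\begin{claim}\label{claim:rigid}
In every optimal schedule of $I\cup J_\sigma$, each machine has exactly one anchor and three level jobs.
If the anchor has type $i$, then these three jobs have levels $P_i$ and bit $a_i^\sigma$.
\end{claim}
\begin{claim}\label{claim:far}
If $A_0$ and $A_1$ are optimal schedules of $I\cup J_0$ and $I\cup J_1$, respectively, then $\dist_I(A_0,A_1)\ge mU$.
\end{claim}

\begin{proof}[Proof of Theorem~\ref{thm:worst}]
Let $\beta$ be the migration factor of the algorithm.
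Consider the two inputs in which $I$ arrives in a fixed order and is followed by $J_0$ or by $J_1$.
Run the algorithm on both with the same random bits.
The two runs have the same schedule $A$ after $I$.
Let $A_0$ and $A_1$ be their final schedules.
By Observation~\ref{obs:exact} and Claim~\ref{claim:exist}, both are optimal with probability at least $1/2$.
Hence Claim~\ref{claim:far} gives
\[
\frac{mU}{2}\le \mathbb E[\dist_I(A_0,A_1)]\le\mathbb E[\dist_I(A,A_0)]+\mathbb E[\dist_I(A,A_1)]\le 2\beta\cdot 9U .\qedhere
\]
\end{proof}

It remains to prove the claims.

\begin{proof}[Proof of Claim~\ref{claim:exist}]
Give each machine one anchor, and call its type the type of the machine.
Give a machine of type $i$ three level jobs with levels $P_i$ and bit $a_i^\sigma$, and a balance job with bit $1-a_i^\sigma$.
Its load is
\[
(11U-7s_i)+(3U+7s_i+3a_i^\sigma)+(5U+3-3a_i^\sigma)=C .
\]

We check that exactly the available jobs are used.
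The three machines of type $1$ use three jobs of level $1$ with bit $\sigma$.
For $i\ge2$, the machines of type $i-1$ use $2n_{i-1}=3\cdot2^{i-1}$ jobs of level $i$ with bit $a_{i-1}^\sigma$.
The machines of type $i$ use the same number with the opposite bit, because $n_i=3\cdot 2^{i-1}$ for $i<L$ and $3n_L=3\cdot2^{L-1}$.
Finally,
\[
\sum_{i=1}^L(-1)^{i-1}n_i=\bigl(1-(-2)^{L-1}\bigr)+(-2)^{L-1}=1 .
\]
Thus $(m+1)/2$ machines have odd type and use a balance job with bit $1-\sigma$.
The other $(m-1)/2$ machines use one with bit $\sigma$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{claim:rigid}]
By Claim~\ref{claim:exist}, the total size is $mC$, so every load is exactly $C$.
There are $m$ anchors, $m$ balance jobs, and $3m$ level jobs.
Two anchors have size at least $20U>C$, so each machine has exactly one anchor.
An anchor and two balance jobs also have size at least $20U$, so each machine has exactly one balance job.
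An anchor, a balance job, and four level jobs have size at least $19U+28>C$, so each machine has exactly three level jobs.

Consider a machine whose anchor has type $i$, whose balance job has bit $c$, and whose level jobs have levels $\ell_1,\ell_2,\ell_3$ and bits $a_1,a_2,a_3$.
Since its load is $C$, we have
\[
7(\ell_1+\ell_2+\ell_3-s_i)+(a_1+a_2+a_3+3c-3)=0 .
\]
The second term lies in $[-3,3]$, so both terms vanish.
Therefore $\ell_1+\ell_2+\ell_3=s_i$ and $a_1=a_2=a_3=1-c$.

Among integer triples with a given sum, the sum of squares is minimized only when the entries differ by at most one.
Indeed, if $x\le y-2$, replacing $(x,y)$ by $(x+1,y-1)$ decreases it.
Hence $\ell_1^2+\ell_2^2+\ell_3^2\ge\|P_i\|_2^2$, with equality only if the levels are $P_i$ up to order.
The sum of the squared levels of all level jobs does not depend on the schedule, and it equals $\sum_i n_i\|P_i\|_2^2$ by the proof of Claim~\ref{claim:exist}.
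Thus equality holds on every machine.

We determine the bits by induction on $i$.
Each machine of type $1$ has a job of level $1$, so all its level jobs have bit $\sigma=a_1^\sigma$.
Suppose that the level jobs on all machines of type $i-1$ have bit $a_{i-1}^\sigma$.
These machines hold $3\cdot2^{i-1}$ jobs of level $i$, which are all the jobs of level $i$ with that bit.
Each machine of type $i$ has a job of level $i$, so its level jobs have the opposite bit $a_i^\sigma$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{claim:far}]
Fix a machine.
If it has different anchors in $A_0$ and $A_1$, then its anchor in $A_0$ is elsewhere in $A_1$.
Otherwise, by Claim~\ref{claim:rigid}, its level jobs in $A_0$ and in $A_1$ have opposite bits.
Then all its level jobs in $A_0$ that belong to $I$ are elsewhere in $A_1$, and there are at least two of them.
So each of the $m$ machines loses a job of $I$, and every job has size at least $U$.
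\end{proof}

\section{Amortized\&Dynamic Case}
When jobs may depart, the two completions can be presented alternately, and amortization does not help.

\begin{theorem}\label{thm:dynamic}
Let $\epsilon$ and $m$ be as in Theorem~\ref{thm:worst}.
For dynamic inputs on $m$ machines, every $(1+\epsilon)$-competitive algorithm, deterministic or randomized, has amortized migration factor at least $m/36=2^{\Omega(1/\epsilon)}$.
The same holds for machine covering.
\end{theorem}
\begin{proof}
First $I\cup J_0$ arrives.
In each of the next $N$ rounds, the current completion departs and the other one arrives.
In every round, the schedules at the beginning and at the end are both optimal with probability at least $1/2$.
By Claim~\ref{claim:far}, the expected total migration is at least $NmU/2$.
The total size of all arrivals and departures is at most $mC+18UN$.
Letting $N\to\infty$ gives $\beta\ge m/36$.

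For machine covering, competitiveness means that the expected smallest load is at least $\OPT/(1+\epsilon)$.
For $I\cup J_\sigma$, the optimum is $C$, and the proof of Observation~\ref{obs:exact} shows that the smallest load is $C$ with probability at least $3/4$.
In that event every load is $C$, so the same argument applies.
\end{proof}

\section{Amortized\&Arrival-only Case}
In this section, we show that the optimal amortized migration factor for arrival-only inputs is $(1/\epsilon)^{\Theta(1)}$.

\subsection{Lower bound}
\begin{theorem}\label{thm:amlower}
Let $0<\epsilon\le1/64$ and $n:=\lfloor1/(32\epsilon)\rfloor$.
For arrival-only inputs, every $(1+\epsilon)$-competitive algorithm, deterministic or randomized, has amortized migration factor at least $(n-1)/8$.
\end{theorem}
\begin{proof}
Take $n$ machines.
First, \emph{long} jobs of sizes $4n+i$ and \emph{short} jobs of sizes $2n+j$ arrive, for $i,j=0,\dots,n-1$.
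Then $n$ \emph{fillers} of size $n$ arrive.
After $s+1$ fillers $(0\le s<n)$, the total size is $n(7n+s)$.

Pair long job $i$ with short job $j=(s-i)\bmod n$.
Then $i+j=s$ for $s+1$ pairs, and $i+j=s+n$ for the others.
Adding a filler to each pair of the first kind makes every load $7n+s$.
Hence $\OPT=7n+s<8n\le1/(4\epsilon)$.

In any optimal schedule, every load is $7n+s$.
Two long jobs, or one long job and two short jobs, have size at least $8n$.
So each machine has one long job $i$ and one short job $j$, and its load forces $i+j\equiv s\pmod n$.
Thus, between optimal schedules for $s$ and $s+1$, every machine loses a job of size at least $2n$.
By Observation~\ref{obs:exact}, each of the last $n-1$ steps has expected migration at least $\frac12\cdot2n^2$.
The total size of the input is less than $8n^2$, and the bound follows.
\end{proof}

\subsection{Upper bound}
We may assume that $\kappa:=1/\epsilon$ is an integer and $\kappa\ge2$.
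We describe a $(1+\epsilon)^2$-competitive algorithm; dividing $\epsilon$ by $3$ then gives ratio $1+\epsilon$.
Define
\[
d:=\lceil\log_{1+\epsilon}\kappa\rceil,\qquad
S:=(2d\kappa+1)^d,\qquad
\lambda:=6d\kappa^2S^2,\qquad
\Gamma:=1+d+2d^2\ln\bigl(2\kappa\lambda^{d+1}\bigr).
\]
We have $d\ge 2$ and $(d+\kappa)\Gamma=O(\kappa^5\log^6\kappa)$ (see Lemma~\ref{lem:param} in Appendix~\ref{app:param}).

The algorithm keeps a \emph{threshold} $T$, which is an integer power of $1+\epsilon$.
A job is \emph{small} if its size is at most $\epsilon T$, and \emph{large} otherwise.
A large job of size $p\le T$ belongs to the \emph{class} $j\in\{1,\dots,d\}$ with
\[
\epsilon T(1+\epsilon)^{j-1}<p\le\epsilon T(1+\epsilon)^j .
\]
A \emph{slot} of class $j$ has length $\epsilon T(1+\epsilon)^j$ and can hold one job of class $j$.
A \emph{configuration} is a vector $q\in\mathbb Z_{\ge0}^d$ such that $q_j$ slots of each class $j$ have total length at most $(1+\epsilon)T$.
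The set $\cQ$ of configurations does not depend on $T$.
Every configuration has at most $\kappa$ slots, and so $|\cQ|\le(\kappa+1)^d\le S$.

A \emph{plan} gives a configuration to each machine, and its \emph{capacity} is the sum of these $m$ vectors.
Let $K\subseteq\{0,\dots,\kappa m\}^d$ be the set of all capacities.
Both $\cQ$ and $K$ are closed under decreasing a coordinate within $\mathbb Z_{\ge0}^d$.
When the large jobs are seated in the slots of a plan, the slots left empty form our buffer.

Let $V$ be the total size of the jobs so far, and let $b\in\mathbb Z_{\ge0}^d$ count the large jobs in each class.
The threshold $T$ is \emph{admissible} if every job has size at most $T$, $V\le mT$, and $b\in K$.
Every $T\ge\OPT$ is admissible, because a slot is at most $1+\epsilon$ times as long as its job.

The procedure is given in Algorithm~\ref{alg:main}.
A \emph{phase} is a maximal sequence of steps with the same threshold.
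A step is \emph{light} if there are at most $m$ large jobs, including the new one, and \emph{heavy} otherwise.
Within a phase, $b$ never decreases, so the light steps precede the heavy ones.

\begin{algorithm}[htb]
\caption{$(1+\epsilon)^2$-competitive algorithm}\label{alg:main}
$T\leftarrow0$\;
\ForEach{arriving job}{
  replace $T$ by the smallest admissible power of $1+\epsilon$ that is at least $T$\;
  \uIf{the step is heavy}{seat the large jobs by Algorithm~\ref{alg:few} if $m<\lambda^{d+1}$, and by Algorithm~\ref{alg:many} otherwise\;}
  \uElseIf{the previous step was heavy}{put the large jobs on distinct machines\;\label{line:spread}}
  \ElseIf{the new job is large}{put it on a machine that has no large job\;}
  from each machine, remove small jobs one at a time until its load is at most $(1+\epsilon)T$\;\label{line:evict}
  put the removed jobs, and the new job if it is small, one at a time on a least loaded machine\;\label{line:greedy}
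}
\end{algorithm}

\begin{theorem}\label{thm:upper}
For arrival-only inputs, Algorithm~\ref{alg:main} is $(1+\epsilon)^2$-competitive and has amortized migration factor $O(\epsilon^{-5}\log^6(1/\epsilon))$.
\end{theorem}

Algorithms~\ref{alg:few} and~\ref{alg:many} keep every large job in a slot of its class.
They move earlier jobs in only two ways.
A \emph{rebuild} replaces the whole plan and reseats all large jobs.
A \emph{repair} changes at most $S$ machines and moves large jobs only among them.
The first heavy step of a phase is always a rebuild.
The heavy steps from one rebuild up to, but excluding, the next rebuild or the end of the phase form an \emph{epoch}.
We will establish the following two lemmas.

\begin{lemma}\label{lem:few}
If $m<\lambda^{d+1}$, then a phase has at most $\Gamma$ epochs, and there are no repairs.
\end{lemma}
\begin{lemma}\label{lem:many}
If $m\ge\lambda^{d+1}$, then a phase has at most $\Gamma$ epochs, and an epoch has at most $2\kappa Sm/\lambda$ repairs.
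\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
We first bound the makespan.
When the threshold took its current value $T$, the value $T/(1+\epsilon)$ was not admissible.
Since $\OPT$ never decreases, $T<(1+\epsilon)\OPT$ holds at all times.

After a light step, each machine has at most one large job; this uses that raising $T$ only turns large jobs into small ones.
After a heavy step, the large jobs sit in slots.
In both cases, the large jobs on a machine have total size at most $(1+\epsilon)T$, so Line~\ref{line:evict} can be carried out.
In Line~\ref{line:greedy}, a least loaded machine has load at most $V/m\le T$ and receives a job of size at most $\epsilon T$.
Hence the makespan is at most $(1+\epsilon)T<(1+\epsilon)^2\OPT$ after every step.

Next we bound the migration of small jobs.
A machine loses small jobs in Line~\ref{line:evict} only if it has received large jobs in this step, say of total size $w>\epsilon T$.
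Its load exceeds $(1+\epsilon)T$ by at most $w$, so it loses at most $w+\epsilon T\le2w$.
Therefore, if the large jobs have migration $M$ in total up to the present step, the total migration is at most
\begin{equation}\label{eq:total}
M+2(M+V).
\end{equation}

It remains to bound $M$.
Call a phase \emph{heavy} if it has had a heavy step.
For a heavy phase with threshold $T$, let $V_T$ be the total size of the jobs at its last step so far.
That step is heavy and $T$ is admissible in it, so
\begin{equation}\label{eq:VT}
\epsilon mT<V_T\le\min\{mT,\,V\}.
\end{equation}
A rebuild in this phase moves at most $V_T$.
The repairs of an epoch move at most
\[
\frac{2\kappa Sm}{\lambda}\cdot S\cdot(1+\epsilon)T\le\frac{\epsilon mT}{2d}\le V_T .
\]
Line~\ref{line:spread} is executed at most once directly after the phase, and it moves at most $V_T$.
Large jobs move on no other occasion.
By Lemmas~\ref{lem:few} and~\ref{lem:many}, $M\le(2\Gamma+1)\sum_TV_T$, where the sum is over the heavy phases.

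By \eqref{eq:VT}, every heavy phase satisfies $mT<\kappa V$.
At most $d$ powers of $1+\epsilon$ satisfy $V\le mT<\kappa V$, and each contributes at most $V$ to the sum.
The phases with $mT<V$ contribute at most $V\sum_{i\ge0}(1+\epsilon)^{-i}=(\kappa+1)V$.
Thus $M\le(2\Gamma+1)(d+\kappa+1)V$, and the theorem follows from \eqref{eq:total} and Lemma~\ref{lem:param}.
\end{proof}

In the rest of the section, we fix a phase and consider its heavy steps.
The vector $b$ is nondecreasing and stays in $K$.

\subsubsection{Upper bound for $m<\lambda^{d+1}$}
Let $K(b):=\{v\in K\mid v\ge b\}$.
This set contains $b$ and all values that $b$ can still take in the phase.
Algorithm~\ref{alg:few} chooses the buffers so that exhausting any one of them eliminates a $1/d$ fraction of these possibilities.

\begin{algorithm}[htb]
\caption{Seating the large jobs when $m<\lambda^{d+1}$}\label{alg:few}
\uIf{this is the first heavy step of the phase, or the new job is large and its class has no empty slot}{
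  for each $j$, let $\theta_j$ be the least integer with $|\{v\in K(b)\mid v_j\le\theta_j\}|\ge|K(b)|/d$\;
  choose $v^*\in K(b)$ with $v^*_j\ge\theta_j$ for all $j$\;
  rebuild with a plan of capacity $v^*$\;
}
\ElseIf{the new job is large}{put it into an empty slot of its class\;}
\end{algorithm}

\begin{proof}[Proof of Lemma~\ref{lem:few}]
For each $j$, fewer than $|K(b)|/d$ vectors $v\in K(b)$ have $v_j<\theta_j$.
The union of these $d$ sets is not all of $K(b)$, so $v^*$ exists.
Since $v^*\ge b$, all large jobs can be seated.

Let $b$ and $b'$ be the count vectors at two consecutive rebuilds.
Then $b'\ge b$, and $b'_j>v^*_j\ge\theta_j$ for some $j$.
Hence $K(b')\subseteq\{v\in K(b)\mid v_j>\theta_j\}$, which gives $|K(b')|\le(1-1/d)|K(b)|$.
These sets are nonempty and $|K|\le(\kappa m+1)^d$.
So the number of rebuilds is at most $1+d^2\ln(\kappa m+1)\le\Gamma$.
\end{proof}

\subsubsection{Upper bound for $m\ge\lambda^{d+1}$}
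The bound just proved grows with $\log m$.
To remove this dependence, we rebuild only for classes that can still receive many jobs, and we serve the other classes by repairs.
Let $e_j$ denote the $j$th unit vector.

\begin{lemma}\label{lem:repair}
Suppose that jobs with count vector $u$ are seated in a plan and $u+e_j\in K$.
Then one more job of class $j$ can be seated by changing at most $S$ machines and moving jobs only among them.
This lowers the capacity of each class by at most $\kappa S$.
\end{lemma}
\begin{proof}
Let $x_\mu\in\cQ$ count the \emph{occupied} slots of machine $\mu$, so that $\sum_\mu x_\mu=u$.
Take a plan $(y_\mu)$ of capacity $u+e_j$, and let $w_\mu:=y_\mu-x_\mu$.
Then $\|w_\mu\|_\infty\le\kappa$ and $\sum_\mu w_\mu=e_j$.
Let $H$ be an inclusion-minimal set of machines with $\sum_{\mu\in H}w_\mu=e_j$.

The family consisting of $-e_j$ and the vectors $w_\mu$ $(\mu\in H)$ sums to zero.
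No nonempty proper subfamily does.
Otherwise, either this subfamily or its complement would avoid $-e_j$, and it could be deleted from $H$.
Order the family as in Lemma~\ref{lem:steinitz}.
Its $|H|+1$ nonempty partial sums are distinct integer points of $[-d\kappa,d\kappa]^d$, and so $|H|<S$.

Give each $\mu\in H$ the configuration $y_\mu$.
The new slots exactly accommodate the large jobs previously on $H$ and the additional job.
Every other machine keeps all its slots, including the empty ones.
The machines in $H$ had at most $\kappa S$ slots, which proves the last statement.
\end{proof}

For $b\in K$, define the \emph{room} of class $j$ by $N_j(b):=\max\{n\mid b+ne_j\in K\}$.
We have $0\le N_j(b)\le\kappa m$.
Since $K$ is closed under decreasing coordinates,
\begin{equation}\label{eq:room}
N_j(b')\le N_j(b)-(b'_j-b_j)\qquad\text{for all } b,b'\in K\text{ with }b\le b'.
\end{equation}
Let $h:=m/\lambda^{d+1}\ge1$.
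Algorithm~\ref{alg:many} averages $d$ plans, one for each class, so that every class gets about a $1/d$ fraction of its room as a buffer.
To \emph{insert} a job means to put it into an empty slot of its class if there is one, and otherwise to perform the repair of Lemma~\ref{lem:repair}.
The lemma always applies, because the seated jobs together with the inserted job have a count vector that is at most $b\in K$.

\begin{algorithm}[htb]
\caption{Seating the large jobs when $m\ge\lambda^{d+1}$}\label{alg:many}
\uIf{this is the first heavy step of the phase, or some $j$ has $N_j(b^\circ)>h$ and $N_j(b)<(1-\frac1{2d})N_j(b^\circ)$\label{line:trigger}}{
  $b^\circ\leftarrow b$\;
  for each $j$, take a plan of capacity $b+N_j(b)e_j$, and let $y^j_q$ be its number of machines with configuration $q$\;
  rebuild with $\lfloor\frac1d\sum_jy^j_q\rfloor$ machines of each configuration $q$, giving the remaining machines no slots\;\label{line:avg}
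  seat as many large jobs as possible, and insert the others one at a time\;\label{line:left}
}
\ElseIf{the new job is large}{insert it\;}
\end{algorithm}

\begin{proof}[Proof of Lemma~\ref{lem:many}]
We first count the epochs.
Each rebuild except the first is triggered in Line~\ref{line:trigger} by some class $j$.
By \eqref{eq:room}, the room of a class never increases.
If $j$ triggers a rebuild for the $r$th time, then its room at the preceding rebuild is greater than $h$ and at most $\kappa m(1-\frac1{2d})^{r-1}$.
Hence $r\le1+2d\ln(\kappa\lambda^{d+1})$.
Summing over the $d$ classes and adding the first rebuild gives at most $\Gamma$ epochs.

Now fix an epoch and write $N_j:=N_j(b^\circ)$.
The plan in Line~\ref{line:avg} is well defined, since $\sum_q\frac1d\sum_jy^j_q=m$.
Without the rounding, class $j$ would have capacity $b^\circ_j+N_j/d$.
The rounding loses less than one machine per configuration, and so at most $\kappa|\cQ|\le\kappa S$ slots in total.
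Therefore:
\begin{itemize}
\item[(i)] at most $\kappa S$ jobs have to be inserted in Line~\ref{line:left};
\item[(ii)] the initial capacity of class $j$ is at least $b^\circ_j+N_j/d-\kappa S$.
\end{itemize}

The $d+1$ intervals $(m/\lambda^{\ell+1},\,m/\lambda^{\ell}]$, $\ell=0,\dots,d$, are disjoint, so one of them contains none of $N_1,\dots,N_d$.
Write it as $(g,\lambda g]$, where $1\le h\le g\le m/\lambda$.
Call class $j$ \emph{scarce} if $N_j\le g$, and \emph{abundant} if $N_j>\lambda g$.
Every class is one or the other.

By \eqref{eq:room}, at most $dg$ jobs of scarce classes arrive after the first step of the epoch.
Together with (i), the number of repairs made for jobs of scarce classes is at most
\begin{equation}\label{eq:repairs}
\kappa S+dg\le2\kappa Sg .
\end{equation}

We claim that no repair is made for a job of an abundant class.
Suppose otherwise, and consider the first such repair, say for class $j$.
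Since $N_j>h$, the test in Line~\ref{line:trigger} ensures that $N_j(b)\ge(1-\frac1{2d})N_j$ throughout the epoch.
By \eqref{eq:room}, the number of jobs of class $j$, including the one being inserted, is at most $b^\circ_j+N_j/(2d)$.
All earlier repairs of the epoch were for scarce classes.
By (ii), \eqref{eq:repairs}, and Lemma~\ref{lem:repair}, the current capacity of class $j$ is at least
\[
b^\circ_j+\frac{N_j}{d}-\kappa S-2\kappa^2S^2g
\;\ge\; b^\circ_j+\frac{N_j}{d}-\frac{\lambda g}{2d}
\;>\; b^\circ_j+\frac{N_j}{2d}.
\]
So class $j$ has an empty slot, a contradiction.

Thus the epoch has at most $2\kappa Sg\le2\kappa Sm/\lambda$ repairs.
\end{proof}

This completes the proof of Theorem~\ref{thm:upper}.

\appendix
\section{Sizes of the Parameters in Algorithm~\ref{alg:main}}\label{app:param}
\begin{lemma}\label{lem:param}
For every integer $\kappa=1/\epsilon\ge2$, we have $d\ge2$ and $(d+\kappa)\Gamma=O(\kappa^5\log^6\kappa)$.
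\end{lemma}
\begin{proof}
Since $1+\epsilon<\kappa$, we have $d\ge2$.
Since $\ln(1+\epsilon)\ge\epsilon/2$, we have $d\le2\kappa\ln\kappa+1$.
Hence $\ln S=d\ln(2d\kappa+1)=O(d\log\kappa)$, and so $\ln\lambda=O(d\log\kappa)$.
It follows that
\[
\Gamma=O(d^3\ln\lambda)=O(d^4\log\kappa)=O(\kappa^4\log^5\kappa).
\]
Multiplying by $d+\kappa=O(\kappa\log\kappa)$ gives the bound.
\end{proof}

\end{document}
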